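# Curvature blowup of shock fronts in an ideal gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth shock front in the two-dimensional Euler equations of an ideal gas can develop infinite curvature in finite time, as the first singularity of the flow. This holds for every adiabatic exponent and every shock strength, and for data arbitrarily close to a planar shock. The singularity occurs at a single point, and the flow ahead of the shock stays smooth.

## 1. Introduction

In 1957, Whitham [Wh57] (see also [Wh74, Chapter 8]) proposed that disturbances run along a curved shock and steepen until the front has a corner. He called the corner a *shock-shock* and identified it with the triple point of Mach reflection. Such corners appear, for instance, in the experiments of Sturtevant and Kulkarny [SK]. The underlying model is the *Euler equations*:

$$\partial_tF_0(U)+\partial_xF_1(U)+\partial_yF_2(U)=0,\qquad U=(\rho,u,v,P),\tag{1.1}$$

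where

$$F_0=(\rho,\rho u,\rho v,E),\quad F_1=(\rho u,\rho u^2+P,\rho uv,(E+P)u),\quad F_2=(\rho v,\rho uv,\rho v^2+P,(E+P)v).$$

Here $\rho$ is the density, $(u,v)$ the velocity, $P$ the pressure, and $E=\frac12\rho(u^2+v^2)+P/(\gamma-1)$ with $\gamma>1$. The speed of sound is $c=\sqrt{\gamma P/\rho}$.

A *shock front solution* consists of a surface $x=\varphi(t,y)$ and solutions $U^-$ in $x\le\varphi$ and $U^+$ in $x\ge\varphi$, whose jumps satisfy

$$[F_1]=\varphi_t[F_0]+\varphi_y[F_2].\tag{1.2}$$

In a suitable frame, a *planar shock* has $\varphi=0$ and constant states with $\bar v^\pm=0$, $\bar u^->\bar c^-$ and $0<\bar u^+<\bar c^+$.

Majda [Ma1, Ma2] proved that these shocks are uniformly stable, and that smooth fronts near them persist for a short time. This leaves open whether the front can cease to be smooth. To settle the matter it is not enough to make the solution break down, for a wave may break somewhere else while the front is still regular.

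The evidence has come from approximate theories. Mostert, Pullin, Samtaney and Wheatley [MPSW] predicted a singularity on a perturbed planar shock from Whitham's geometrical shock dynamics, and Tabak and Rosales [TR] studied focusing in an asymptotic model for weak shocks. Majda and Rosales [MR] derived an amplitude equation for the formation of Mach stems, which Coulombel and Williams [CW] analyzed rigorously. That mechanism requires a weakly stable shock, and so does not operate in an ideal gas. Omelchenko [Om] computed the finite jump in curvature caused by an incident weak discontinuity.

For (1.1) itself, gradient blowup is by now well understood in flows that contain no shock beforehand; see [Ch, LS, BSV, AS, KWYY]. We know of no earlier proof that a uniformly stable front becomes singular. Here we give one.

**Theorem 1.1 (Curvature blowup).** *Let $\gamma>1$, let $\bar U^\pm$ be any planar shock, and let $k\ge1$ and $\varepsilon>0$. There are $T>0$ and a $C^\infty$ shock front solution of (1.1)–(1.2) on $[0,T)\times\mathbb R^2$ with the following properties.*

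1. *It equals the planar shock outside a bounded set, and $|U^\pm-\bar U^\pm|+|\nabla\varphi|<\varepsilon$. At $t=0$, the $C^k$ norms of $U^\pm-\bar U^\pm$ and $\varphi_y$ are less than $\varepsilon$.*
2. *$U^-$ extends to a smooth solution beyond $t=T$, and $U^--\bar U^-$ vanishes to infinite order at $(T,0,0)$.*
3. *$U^+$ and $\nabla\varphi$ extend continuously to $t=T$, and smoothly except at $x=y=0$.*
4. *For some $C>0$ and all $t$ near $T$,*

$$\frac1{C(T-t)}\le\sup_y|\varphi_{yy}(t,y)|\le\frac C{T-t}.$$

*Moreover, $\varphi_y(T,y)/|y|^{1/3}$ has a positive limit as $y\to0-$.*

The shape of the front comes from a local construction, in which we move the singular time to $t=0$.

**Theorem 1.2 (The shape of the front).** *For any planar shock there is $\delta\in(0,1)$ such that the following holds for all small $\beta>0$ and some $\kappa=\kappa(\beta)<0$. Near the origin in $\{t\le0,\ t+\beta y\le0\}$ there is a shock front solution, smooth except at the origin, with*

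$$\varphi_y=\beta\kappa a+o(|a|+|y|^{1/2}),\qquad\text{where } a^3+\delta\beta y\,a=t+\beta y,\quad a\in\mathbb R,$$

*and*

$$\varphi_{yy}(t,-t/\beta)\sim\frac{\beta^2\kappa}{\delta|t|}\qquad\text{as }t\to0-.$$

A compression wave overtakes the shock obliquely from behind. The shock absorbs each part of the wave before it can break, up to the instant $t=0$. Meanwhile the front emits a sound wave and a wave of entropy and vorticity, whose gradients grow like that of the incident wave. We have to show that these do not break first.

The proof of Theorem 1.2 straightens the incident wave, using the coordinates of Alinhac [Al] and Christodoulou [Ch], and solves the equations to infinite order at the origin. We remove the error by solving backward from the singular time, as was done for Schrödinger equations in [Mer, BW]. A shock is irreversible, but the flow ahead of it can absorb the error in (1.2) and remain smooth.

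The proof of Theorem 1.1 continues the solution into the wedge $0<t+\beta y\le\beta y$, which contains the emitted waves. There we use John's decomposition of the gradient [Jo]. The transverse derivatives enter the Riccati equations as forcing terms that lose derivatives. We control them through weighted bounds on derivatives of all orders, a device used for nonlocal equations in [NS, Hu]. In the end, the reflected sound wave survives because its reflection coefficient is less than one.

The flow ahead of our shock is uniform to infinite order at the singular point, but it is not exactly uniform, as it is in Whitham's theory. Nor do we justify his approximation, since the disturbance here travels along the front faster than sound. It would be interesting to treat an exactly uniform flow ahead of the shock, to prove that the singularity is stable, and to continue the solution past $T$ with a triple point. We do not address these questions.

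## 2. Proof of Theorem 1.2

Let $s=t+\beta y$ and $\theta=\beta y$, so that $t=s-\theta$. We write $U=U^+$, $\bar U=\bar U^+$ and $\nabla\varphi=(\varphi_s,\varphi_\theta)$. Then (1.1) becomes

$$\mathcal N(U):=\partial_sU+A(U)\partial_xU+B(U)\partial_\theta U=0,\tag{2.1}$$

where $A=(F_0'+\beta F_2')^{-1}F_1'$ and $B=\beta(F_0'+\beta F_2')^{-1}F_2'$. For small $\beta$, this system is symmetrizable hyperbolic in $s$, with constant multiplicities.

Near $\bar U$, the eigenvalues of $A$ satisfy $\lambda_1<0<\lambda_2=\lambda_3<\lambda_4$, and they equal $u-c,u,u+c$ when $\beta=0$. The double eigenvalue $u/(1+\beta v)$ is linearly degenerate. Choose smooth dual bases of right and left eigenvectors $e_i$ and $l_i$, with $d\lambda_i\cdot e_i=1$ for $i=1,4$. Let $b_{ij}=l_iBe_j=O(\beta)$ and $b_i=b_{ii}$. Constant multiplicity implies that $b_{23}=b_{32}=0$ and $b_2=b_3$. A bar denotes the value at $\bar U$.

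Since $F_1'(\bar U^\pm)$ is invertible, we may solve (1.2) near the planar shock for either state:

$$U=H(\nabla\varphi,U^-)\quad\Longleftrightarrow\quad U^-=\tilde H(\nabla\varphi,U).\tag{2.2}$$

Let $H(p,q)=H(p,q,\bar U^-)$, and let $H_p,H_q$ be its derivatives at $(0,0)$. They are linearly independent, because $[F_0]$ and $[F_2]$ are. Set

$$H^i=\bar l_iH_p,\qquad R_i=\frac{\bar\lambda_1H^i}{\bar\lambda_iH^1}.$$

**Lemma 2.1.** *If $\beta=0$, then $H^1>0$ and $|R_4|<1$.*

The proofs of all lemmas are in Appendix A. We fix $\delta\in(0,1)$ such that

$$|R_4|<\delta^3\quad\text{for all small }\beta,\tag{2.3}$$

and define $\kappa<0$ by

$$\kappa H^1=\bar\lambda_1(1-\delta\bar b_1).\tag{2.4}$$

Let $d=|s|+|x|+|\theta|$. Consider functions that are smooth, up to the boundary of their domain, except at the origin. We call such a function *tempered* if each derivative is $O(d^{-N})$ for some $N$, and *flat* if each derivative is $O(d^N)$ for every $N$. Let

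$$Q=\{s\le0,\ s\le\theta\},\qquad Q^*=\{s\le\theta\}=\{t\le0\}.$$

**Lemma 2.2.** *Let $\Gamma=Q$ or $Q^*$. Near the origin, let $\varphi$ be tempered on $\Gamma$, and let $U$ be tempered on $\{(s,\theta)\in\Gamma,\ x\ge\varphi\}$. Suppose that $U-\bar U$, $\varphi$ and $\nabla\varphi$ tend to zero at the origin, that $|\nabla U|\lesssim1/d$, and that $\mathcal N(U)$ and $U|_{x=\varphi}-H(\nabla\varphi)$ are flat.*

*Then there are a flat $V$ and a smooth solution $U^-$ of (1.1) on a slab $|t|\le t_0$, with $U^--\bar U^-$ flat, such that $(U^-,U+V,\varphi)$ is a shock front solution over $\Gamma$ near the origin.*

*If $\Gamma=Q^*$, this is the restriction of a solution on $[-t_0,0]\times\mathbb R^2$ that is smooth except at the origin and equals the planar shock outside a bounded set. We may take $\sup(|U^\pm-\bar U^\pm|+|\nabla\varphi|)$ as small as we please.*

It therefore suffices to solve the equations up to flat errors.

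### The equations along the incident wave

We seek $s=S$, $x=X$ and $U$ as functions of $(r,a,\theta)$. The front will be $r=0$, and the incident wave will travel on the surfaces $a=\text{const}$. The coordinate vector fields of $(s,a,\theta)$ are

$$L=S_r^{-1}\partial_r,\qquad D_a=\partial_a-S_aL,\qquad D_\theta=\partial_\theta-S_\theta L.$$

With $\nu=D_aX$ and $\zeta=D_\theta X$, the derivatives in (2.1) are

$$\partial_x=\nu^{-1}D_a,\qquad\partial_s=L-(LX)\partial_x,\qquad\partial_\theta|_{s,x}=D_\theta-\zeta\partial_x.\tag{2.5}$$

Let $\Lambda(U,\zeta)$ and $l(U,\zeta)$ be the eigenvalue and left eigenvector of $A-\zeta B$ that continue $\lambda_1$ and $l_1$. Where $\nu\ne0$, (2.1) follows from

$$\begin{aligned}
&\mathcal E_0:=LX-\Lambda=0,\qquad\mathcal E_1:=l\,(LU+BD_\theta U)=0,\\
&\mathcal E_i:=\bar l_i\big(\nu(LU+BD_\theta U)+(A-\zeta B-\Lambda)D_aU\big)=0,\qquad i=2,3,4.
\end{aligned}\tag{2.6}$$

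On $r=0$ we introduce the unknown $p(a,\theta)$, which stands for $\varphi_s$, and require that

$$\mathcal B_1:=X_a-pS_a=0,\qquad\mathcal B_2:=U-H(p,X_\theta-pS_\theta)=0.\tag{2.7}$$

Give $r,a,\theta$ the weights $3,1,2$. The words *homogeneous* and *conic* will refer to these weights. Let $\omega=(r^4+a^{12}+\theta^6)^{1/12}$. Let $\mathcal O^m$ be the class of smooth functions on a punctured neighborhood of the origin such that

$$|\partial_r^i\partial_a^j\partial_\theta^nf|\lesssim\omega^{m-3i-j-2n}\qquad\text{for all }i,j,n.$$

We use the same notation on $r=0$. A function there extends to $\mathcal O^m$ by means of a cutoff that is homogeneous of degree zero.

Let $g=a^3+\delta\theta a$ and $c_i=1-\bar\lambda_1/\bar\lambda_i$ for $i=2,3,4$. Fix $c_*\in(1,c_4)$, so that $c_*<c_i$ for each $i$, and let

$$\Omega=\{r\ge0,\ g-c_*r\le\theta|\theta|^{1/2}\}.$$

On $\Omega\setminus\{0\}$, define $a_i$ by

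$$g(a_i,\theta)=g(a,\theta)-c_ir,\qquad i=2,3,4.$$

The root is unique and simple. This is clear for $\theta>0$. For $\theta=0$ the right side is negative, and for $\theta<0$ it lies below both critical values of $g$. Hence $a_i$ is smooth and homogeneous of degree one on a conic neighborhood of $\Omega\setminus\{0\}$, and we cut it off outside. It equals $a$ on $\Omega\cap\{r=0\}$, and on $\Omega$ it is annihilated by

$$T_i=c_i\partial_a+g_a\partial_r.$$

**Lemma 2.3.** *Let $m>0$ not be an integer. Each of the following problems has a solution $w\in\mathcal O^m$.*

1. *$\partial_rw=f$ on $\Omega$, for $f\in\mathcal O^{m-3}$.*
2. *$\partial_aw=f$ on $\Omega\cap\{r=0\}$, for $f\in\mathcal O^{m-1}$.*
3. *$T_iw=f$ on $\Omega$ and $w=w_0$ on $\Omega\cap\{r=0\}$, for $f\in\mathcal O^{m-1}$ and $w_0\in\mathcal O^m$.*

### A solution to infinite order

We say that a correction has *level $m$* if $\dot U,\dot p\in\mathcal O^m$ and $\dot S,\dot X\in\mathcal O^{m+2}$. We say that a residual has level $m$ if, on $\Omega$,

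$$\mathcal E_0,\mathcal E_2,\mathcal E_3,\mathcal E_4\in\mathcal O^{m-1},\quad\mathcal E_1\in\mathcal O^{m-3},\quad\mathcal B_1\in\mathcal O^{m+1},\quad\mathcal B_2\in\mathcal O^m.$$

With $a_1=a$, our first approximation is

$$S^0=g-r,\qquad X^0=-\bar\lambda_1r,\qquad p^0=\kappa a,\qquad U^0=\bar U+\kappa\sum_{i=1}^4H^ia_i\bar e_i.\tag{2.8}$$

Its residual has level $2$. Indeed, $LX^0=\bar\lambda_1$ and $\bar l_1\partial_rU^0=0$. Also $\nu=-\bar\lambda_1g_a$ and $\nu L+(\bar\lambda_i-\bar\lambda_1)D_a=\bar\lambda_iT_i$. On $r=0$ we have $X^0=0$ and $U^0-\bar U=H_pp^0$. All other terms have level $2$ by counting weights.

Let $m_0=1.95$. Suppose that an approximation differs from (2.8) at level $m_0$, and add to it a correction of level $m\ge m_0$. Modulo level $m+\frac12$, the residual changes by

$$\begin{aligned}
&\dot{\mathcal B}_1=\dot X_a,\qquad\dot{\mathcal E}_0=\bar\lambda_1\dot S_r-\dot X_r,\qquad\dot{\mathcal E}_1=-\partial_r(\bar l_1\dot U),\\
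&\dot{\mathcal B}_2=\dot U-H_p\dot p-H_q\dot X_\theta,\qquad\dot{\mathcal E}_i=\bar\lambda_iT_i(\bar l_i\dot U)+\mathcal M_i(\dot S,\dot X),\quad i=2,3,4.
\end{aligned}\tag{2.9}$$

Here $\mathcal M_i(\dot S,\dot X)\in\mathcal O^{m-1}$ collects the variations of $\nu$, $L$ and $D_a$ at (2.8). Each omitted term gains at least a factor in $\mathcal O^{m_0-1}$.

The system (2.9) is triangular. By Lemma 2.3, we can cancel any residual of non-integer level $m$ in the following order:

- $\dot{\mathcal B}_1$ determines $\dot X$ on $r=0$, and we extend it;
- $\dot{\mathcal E}_0$ determines $\dot S$, and $\dot{\mathcal E}_1$ determines $\bar l_1\dot U$;
- since $H^1\ne0$, $\dot{\mathcal B}_2$ determines $\dot p$ and the boundary values of $\bar l_i\dot U$ for $i\ge2$;
- $\dot{\mathcal E}_i$ determines $\bar l_i\dot U$ for $i\ge2$.

We do this for $m=m_0,m_0+\frac12,m_0+1,\dots$, and sum the corrections asymptotically with shrinking cutoffs. The result satisfies

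$$U-U^0,\ p-p^0\in\mathcal O^{m_0},\qquad S-S^0,\ X-X^0\in\mathcal O^{m_0+2},\tag{2.10}$$

and its residual vanishes on $\Omega$ to infinite order at the origin.

Let $\mu=3a^2+\delta\theta+r$, and let $\mathcal G$ be the set of small $(r,a,\theta)$ with $r\ge0$ and $(S,\theta)\in Q$. We claim that $\mathcal G\subset\Omega$ and that, on $\mathcal G$,

$$\nu=|\bar\lambda_1|\,\mu\,(1+o(1)),\qquad\mu\approx a^2+|\theta|+r,\qquad\omega^3\lesssim d\lesssim\mu\lesssim\omega^2.\tag{2.11}$$

### Proof of (2.11)

By (2.10),

$$\nu=-\bar\lambda_1g_a+\mathcal O^{m_0+1},\qquad\zeta=-\bar\lambda_1\delta a+\mathcal O^{m_0}.\tag{2.12}$$

This says too little on the axis $a=\theta=0$, $r>0$, so we use the equation there. The axis is interior to $\Omega$, and on it $D_aa_i=o(1)$ for $i\ge2$. Hence

$$L\nu=D_a\Lambda+o(1)=\kappa H^1+\delta\bar b_1\bar\lambda_1+o(1)=\bar\lambda_1+o(1).$$

The first equality uses $[L,D_a]=0$ and (2.6), the second uses $\partial_\zeta\Lambda=-b_1$ at $\zeta=0$ and (2.12), and the last uses (2.4). Thus $\nu=|\bar\lambda_1|r+o(r)$ on the axis.

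Now $\tilde\nu=\nu-|\bar\lambda_1|\mu$ belongs to $\mathcal O^{m_0+1}$. If $r^{1/3}\ge|a|+|\theta|^{1/2}$, the mean value theorem gives

$$|\tilde\nu|\le o(r)+C|a|r^{m_0/3}+C|\theta|r^{(m_0-1)/3}.$$

Otherwise $\omega^2\lesssim a^2+|\theta|$. Since $m_0/3>1/2$, in both cases $\tilde\nu=o(a^2+|\theta|+r)$ for $r\ge0$.

If $\theta\ge0$, then $\mu\approx a^2+|\theta|+r$. If $\theta<0$, then $S\le\theta$ gives $|\theta|\le r+o(a^2+|\theta|+r)$, and the same conclusion follows from $\delta<1$. The comparisons with $d$ follow from (2.8) and (2.10). Finally, on $\mathcal G$,

$$g-c_*r-\theta|\theta|^{1/2}=S-(c_*-1)r-\theta|\theta|^{1/2}+o(\omega^3)\le-C^{-1}(|S|+r+|\theta|^{3/2})+o(\omega^3).$$

The right side is negative, because $|S|+r+|\theta|^{3/2}\approx\omega^3$. So $\mathcal G\subset\Omega$.

### Return to the physical variables

Fix a small $(s,\theta)\in Q$. Since $S_r=-1+o(1)$, the equation $S=s$ determines $r$ as a function of $a$. At any zero of this function, other than the origin, $S_a=\mu(1+o(1))>0$. It therefore has exactly one small zero $a_0$, and $r\ge0$ exactly when $a\ge a_0$. On that interval $X$ increases, by (2.11).

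Set $\varphi(s,\theta)=X(0,a_0,\theta)$. We have shown that $(S,X,\theta)$ maps $\mathcal G$ bijectively onto $\{(s,\theta)\in Q,\ x\ge\varphi\}$ near the origin, and is a diffeomorphism away from the origin. By (2.7), $\nabla\varphi=(p,X_\theta-pS_\theta)$ up to a flat error. By (2.5) and (2.11), $\mathcal N(U)$ and $U|_{x=\varphi}-H(\nabla\varphi)$ are flat.

From now on $\partial_\theta$ is taken at fixed $(s,x)$. Let $w_i=l_i(U)\partial_xU$. We record the following bounds:

$$|\partial_s^i\partial_x^j\partial_\theta^nU|+|\partial_s^{i+j}\partial_\theta^n\nabla\varphi|\lesssim\mu^{(1-3i-3j-2n)/2}\qquad(i+j+n\ge1),\tag{2.13}$$

where the bound for $\varphi$ is meant on the front, and

$$|U-\bar U|+|\nabla\varphi|\lesssim d^{1/3},\qquad|\varphi_\theta|\lesssim d^{0.65},\qquad|x-\bar\lambda_1s|\lesssim\mu^{3/2}+d^{5/4},\tag{2.14}$$

$$w_1=-\frac{1-\delta\bar b_1+o(1)}\mu,\qquad|w_i|\lesssim|s|^{-2/3}\quad(i\ge2),\tag{2.15}$$

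$$\int_{d\le h}\mu^{-1}\,dx\lesssim h^{1/3}\ \text{ at fixed }(s,\theta),\qquad\int_{d\le h}\mu^{-1}\,ds\lesssim h^{1/3}\ \text{ along the front at fixed }\theta.\tag{2.16}$$

### Proof of (2.13)–(2.16)

Say that $f$ has *order $n$* if every product of $L,D_a,D_\theta$ of total weight $j\ge0$ maps $f$ to $O(\mu^{(n-j)/2})$. The weights of these fields are $3,1,2$. Since $\mu\lesssim\omega^2$, a function in $\mathcal O^n$ has order $n$ when $n\le0$.

By (2.11) and (2.12), $|\nu|\approx\mu$ and $|D_a\nu|+|\zeta|\lesssim|a|+\omega^{m_0}\lesssim\mu^{1/2}$. So $\nu$ has order $2$, $\nu^{-1}$ has order $-2$, and $\zeta$ has order $1$. By (2.5), $\partial_s$ and $\partial_x$ lower the order by $3$, and $\partial_\theta$ lowers it by $2$. Since $D_aU\in\mathcal O^0$, $D_\theta U\in\mathcal O^{-1}$ and $LU\in\mathcal O^{-2}$, this proves (2.13) for $U$. For $\nabla\varphi$, use that $S_a\approx\mu\approx\omega^2$ on the front.

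The bounds (2.14) follow from (2.8), (2.10) and (2.11). The formula for $w_1$ follows from $l_1D_aU=\kappa H^1+o(1)$ and (2.4). Next,

$$(A-LX)\partial_xU=\mathcal N(U)-LU-B\partial_\theta U=O(\omega^{-2}),$$

which gives the rest of (2.15). For (2.16), change the variable of integration to $a$.

We may now apply Lemma 2.2 with $\Gamma=Q$. The flat correction does not affect (2.13)–(2.16), and we keep the name $U$ for the exact solution.

On the front, $\varphi_y=\beta(\varphi_s+\varphi_\theta)=\beta\kappa a_0+O(\omega^{m_0})$ and $g(a_0,\theta)=s+o(\omega^3)$. Since $g_a\approx\omega^2$ there, the first formula of Theorem 1.2 follows. At $s=0$ and $\theta=-t>0$ we have $a_0=o(\theta^{1/2})$, and hence

$$\varphi_{yy}=\beta^2\big(p_a/S_a+O(\theta^{-1/2})\big)=\frac{\beta^2\kappa+o(1)}{\delta\theta}.$$

This proves Theorem 1.2. ∎

## 3. Proof of Theorem 1.1

We extend the solution from $Q$ to $Q^*$, keeping the flow $U^-$ supplied by Lemma 2.2. The work is done one scale at a time.

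Let $h>0$ be small and $\epsilon=h^{1/2}$. Divide $s,x,\theta$ and $\varphi$ by $h$, and keep their names. This leaves the equations unchanged. Let $\xi=x-\varphi$ and $\hat U(s,\xi,\theta)=U(s,x,\theta)$, and write $\mathbf U=(\hat U-\bar U,\nabla\varphi)$. The problem becomes

$$\mathcal L\hat U:=\hat U_s+(A-\varphi_s-\varphi_\theta B)\hat U_\xi+B\hat U_\theta=0\quad(\xi>0),\qquad\hat U=H(\nabla\varphi,U^-)\quad(\xi=0).\tag{3.1}$$

On bounded sets, the rescaled $U^--\bar U^-$ is $O(\epsilon^N)$ in $C^N$ for every $N$.

Let $k_0=(1-\delta)/3$. For $0\le\sigma\le1$, let

$$D_\sigma=\{-1\le s\le\sigma,\ |\theta-1|\le k_0(2-s),\ 0\le\xi\le M(3-s)\},$$

and let $D'_\sigma$ be its face $\xi=0$. Note that $\theta\ge\delta$ on $D_1$, and that the solution is known on $D_0$. We take $M$ large and then $\beta$ small, so that the slanted faces are spacelike. Afterwards we choose a large $K$, a small $\eta$, and finally $\epsilon$. Implicit constants are independent of $\epsilon$ and $\sigma$.

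We use two results of Majda [Ma1, Ma2], in the form given in [Me2] and [BS, Chapters 12 and 15]. They apply to (2.1) for small $\beta$, because uniform stability is an open condition for systems of constant multiplicity [Me1]. Let $\|\cdot\|_\tau$ and $|\cdot|_\tau$ denote the $L^2$ norms with weight $e^{-\tau s}$ in the interior and on the boundary.

**(M1)** Let the coefficient $\mathbf U$ of $\mathcal L$ be Lipschitz and uniformly small on $\{\xi\ge0\}$. Consider

$$\mathcal LV=F\quad(\xi>0),\qquad V-H_p\psi_s-H_q\psi_\theta=G\quad(\xi=0).$$

For $L^2$ sources that vanish in the past, there is a unique solution that vanishes in the past. For $\tau\ge\tau_0$, solutions in the weighted spaces satisfy

$$\tau\|V\|_\tau^2+|V|_\tau^2+|\nabla\psi|_\tau^2+\tau^2|\psi|_\tau^2\le C_0\big(\tau^{-1}\|F\|_\tau^2+|G|_\tau^2\big).\tag{3.2}$$

In the variables $(s,\xi,y)$, the constant $C_0$ is uniform for small $\beta$. By scaling, only $\tau_0$ depends on the Lipschitz constant.

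**(M2)** Smooth shock data that are uniformly close to the planar shock, equal to it outside a bounded set, and compatible to all orders generate a unique smooth shock front solution for a short time.

In (M1) we have left out the upstream perturbation, which decouples and vanishes when its source does. We need local versions of both results.

**Lemma 3.1.** *Let $\mathbf U$ be small and $K'$-Lipschitz on $D_\sigma$, and let $\epsilon$ be small. Let $V$ and $\psi$ be smooth, with*

$$|\mathcal LV|\le K'(|V|+|\nabla\psi|)+F\ \text{ on }D_\sigma,\qquad|V-H_p\psi_s-H_q\psi_\theta|\le\epsilon^{1/8}|\nabla\psi|+K'|\psi|+G\ \text{ on }D'_\sigma.$$

*Then, for $\tau\ge\tau_0(K')$ and with norms over $D_\sigma$ and $D'_\sigma$,*

$$\sup_{0\le s\le\sigma}e^{-2\tau s}\|V(s)\|_{L^2}^2+\tau\|V\|_\tau^2+|\nabla\psi|_\tau^2+\tau^2|\psi|_\tau^2\le C\big(\tau^{-1}\|F\|_\tau^2+|G|_\tau^2\big)+C_\tau I,$$

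*where $I=\|V\|_{L^2(D_0)}^2+\|\psi\|_{H^1(D_0')}^2$. If $V$ and $\psi$ vanish for $s\le0$, the same holds on the intersection of $D_\sigma$ with a dilate of $D_1$.*

**Lemma 3.2.** *A smooth solution of (3.1) on $D_\sigma$, where $\sigma<1$ and $\mathbf U$ is small, extends smoothly to $D_{\sigma'}$ for some $\sigma'>\sigma$.*

On $D_0$ we have $\mu\gtrsim h$ in the original variables. So (2.13), (2.14) and (2.16) give

$$|\varphi|+|\mathbf U|\lesssim\epsilon^{2/3},\qquad|(\epsilon\partial_s)^i(\epsilon\partial_\xi)^j\partial_\theta^n\mathbf U|\lesssim\epsilon\quad(i+j+n\ge1)\qquad\text{on }D_0,\tag{3.3}$$

$$\|\partial_\theta U\|_{L^2(D_0)}+\|\varphi_\theta\|_{H^1(D_0')}\lesssim\epsilon^{1.3}.\tag{3.4}$$

We shall show that the solution exists on $D_1$ and satisfies

$$|\varphi|+|\mathbf U|\le\epsilon^{1/4},\tag{3.5}$$

$$|\hat U_\theta|\le\epsilon^{0.55},\tag{3.6}$$

$$|\hat U_\xi|\le K.\tag{3.7}$$

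For large $K$ and small $\epsilon$, these hold on $D_0$ with half the right sides, by (3.3). Suppose that they hold for a smooth solution on $D_\sigma$. We shall bound all its derivatives, and improve each of the three bounds by a factor of two.

Since $H_p$ and $H_q$ are independent, the boundary condition expresses $\nabla\varphi$ as a smooth function of $\hat U$ and $U^-$. Together with (3.1), this gives

$$|\nabla\mathbf U|\lesssim1,\qquad|\partial_\theta\mathbf U|+|\varphi_\theta|\lesssim\epsilon^{0.55},\tag{3.8}$$

where we bound $\varphi_\theta$ by integrating in $s$. With

$$Z=(Z_1,Z_2,Z_3)=(\epsilon\partial_s,\ \epsilon^{0.45}\partial_\theta,\ \epsilon\partial_\xi),$$

it follows that $|Z\mathbf U|\lesssim\epsilon$.

### Derivatives of all orders

Let $E_n=\sum_{|\alpha|\le n}\|Z^\alpha\mathbf U\|_\tau$. We claim that

$$E_n\le C_n\epsilon^{2/3}\qquad\text{for every }n.\tag{3.9}$$

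Different values of $\tau$ give equivalent norms, so we may enlarge $\tau$ with $n$. Since $\varphi$ does not depend on $\xi$, its norms on $D_\sigma$ and $D'_\sigma$ are comparable.

For $n=0$, apply Lemma 3.1 to $(\hat U-\bar U,\varphi)$, with $F=0$ and $G=O(\epsilon)$. This also gives

$$\sup_s\|\hat U(s)-\bar U\|_{L^2}\lesssim\epsilon^{2/3}.\tag{3.10}$$

In the stretched variables whose coordinate fields are $Z$, the domains $D_{\sigma'}$ for $0\le\sigma'\le\sigma$ are uniformly Lipschitz. Hence the Gagliardo–Nirenberg inequalities hold on them with uniform constants. Let $\Pi$ be a product of at least two factors $Z^{\alpha_j}\mathbf U$, with $|\alpha_j|\ge1$ and $\sum|\alpha_j|\le n+1$. Applying these inequalities to $Z\mathbf U$, we find that

$$\|\Pi\|_\tau\le C\epsilon E_n+C_\tau\epsilon^{5/3},\tag{3.11}$$

where $C$ is independent of $\tau$. To insert the weight, integrate the squared inequalities on $D_{\sigma'}$ against $e^{-2\tau\sigma'}d\sigma'$, and use (3.3) for $s\le0$.

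Let $n\ge1$, and apply to (3.1) a product $Z^\alpha$ of $Z_1$ and $Z_2$ with $|\alpha|=n$. In the interior, $\mathcal LZ^\alpha\hat U$ is a sum of bounded multiples of terms $\epsilon^{-1}\Pi$. On the boundary, the term of top order is the derivative of $H$ applied to $\nabla Z^\alpha\varphi$, and that derivative is within $O(\epsilon^{1/4})$ of $(H_p,H_q)$. The other boundary terms have norm at most $C_\tau(E_{n-1}+\epsilon^{2/3})$, by (3.11) and the flatness of $U^--\bar U^-$. Lemma 3.1 and (3.3) therefore give

$$\|Z^\alpha\mathbf U\|_\tau^2\le C\tau^{-1}E_n^2+C_\tau\big(E_{n-1}^2+\epsilon^{4/3}\big).\tag{3.12}$$

The coefficient of $\hat U_\xi$ in (3.1) is invertible. So $Z_3\hat U$ is a combination of $Z_1\hat U$ and $\epsilon^{0.55}Z_2\hat U$, with coefficients that are smooth in $\mathbf U$. Induction on the number of factors $Z_3$, with (3.11), extends (3.12) to all $|\alpha|=n$. Taking $\tau$ large proves (3.9).

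The Sobolev inequality in the stretched variables now gives

$$|Z^\alpha\mathbf U|\le C_\alpha\epsilon^{-1}\qquad\text{for every }\alpha.\tag{3.13}$$

Interpolating between $|Z\mathbf U|\lesssim\epsilon$ and (3.13) with $|\alpha|\le201$, we obtain

$$|Z^2\mathbf U|\lesssim\epsilon^{0.99}.\tag{3.14}$$

### Proof of (3.5)

Each slice $s=\text{const}$ is a rectangle whose sides are bounded below. By (3.10) and the Lipschitz bound (3.8), $|\hat U-\bar U|\lesssim\epsilon^{1/3}$. The boundary condition gives the same bound for $\nabla\varphi$, and integration in $s$ gives it for $\varphi$. This improves (3.5).

### Proof of (3.6)

Let $V=\partial_\theta U=\hat U_\theta-\varphi_\theta\hat U_\xi$ and $\psi=\varphi_\theta$. Differentiating (2.1) gives $|\mathcal LV|\lesssim|V|$. On the boundary, $V+\psi\hat U_\xi$ is the $\theta$ derivative of $H(\nabla\varphi,U^-)$. Thus Lemma 3.1 applies with $F=0$ and $G=O(\epsilon^2)$. By (3.4) and the trace inequality for $\psi$,

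$$\sup_{s\ge0}\|\hat U_\theta(s)\|_{L^2}^2\lesssim\epsilon^{2.6}.\tag{3.15}$$

Suppose that $|\hat U_\theta|\ge\frac12\epsilon^{0.55}$ at some point. By (3.14), $|Z\hat U_\theta|\lesssim\epsilon^{0.54}$. So $|\hat U_\theta|\ge\frac14\epsilon^{0.55}$ on a rectangle in the same slice, with sides comparable to $\epsilon^{1.01}$ in $\xi$ and $\epsilon^{0.46}$ in $\theta$. Then the left side of (3.15) is at least a multiple of $\epsilon^{1.1+1.47}=\epsilon^{2.57}$. This is impossible for small $\epsilon$, and so (3.6) improves.

### Proof of (3.7)

We work in the variables $(s,x,\theta)$. Here $o(1)$ refers to $\epsilon\to0$ with the other constants fixed. By (3.8) and (3.14),

$$|\partial_\theta U|\lesssim\epsilon^{0.55},\qquad|\partial_\theta^2U|=|\hat U_{\theta\theta}-2\varphi_\theta\hat U_{\xi\theta}+\varphi_\theta^2\hat U_{\xi\xi}-\varphi_{\theta\theta}\hat U_\xi|\lesssim\epsilon^{0.09}.\tag{3.16}$$

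Let $W=\partial_xU$, $w_i=l_iW$ and $v_i=l_i\partial_\theta U$. Differentiating (2.1) and using (3.16), we find that

$$(\partial_s+\lambda_i\partial_x)v_i=o(1),\qquad(\partial_s+\lambda_i\partial_x)w_i+l_iB\,\partial_\theta W=\mathcal Q_i(W)+o(1),$$

where

$$\mathcal Q_i(W)=\big(dl_i\cdot(\lambda_i-A)W\big)W-l_i(dA\cdot W)W.$$

If $W$ lies in a single eigenspace of $A$, then differentiating $l_iA=\lambda_il_i$ shows that $\mathcal Q_i(W)=-(d\lambda_i\cdot W)w_i$.

Let $\mathcal D_i=\partial_s+\lambda_i\partial_x+b_i\partial_\theta$. Then

$$l_iB\,\partial_\theta W=b_i\partial_\theta w_i+\sum_{j:\lambda_j\ne\lambda_i}b_{ij}\partial_xv_j+o(1),\qquad(\lambda_i-\lambda_j)\partial_xv_j=\mathcal D_iv_j+o(1).$$

Consequently

$$\tilde w_i=w_i+\sum_{j:\lambda_j\ne\lambda_i}\frac{b_{ij}}{\lambda_i-\lambda_j}v_j=w_i+o(1)$$

satisfies

$$\mathcal D_i\tilde w_i=-\chi_iw_i^2+O\Big(\sum_{\lambda_j\ne\lambda_n}|w_jw_n|\Big)+o(1),\tag{3.17}$$

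where $\chi_1=\chi_4=1$ and $\chi_2=\chi_3=0$.

Differentiating the boundary condition in $s$ gives $-\bar\lambda_iw_i=H^i\varphi_{ss}+o(1)$. Hence

$$w_i=R_iw_1+o(1)\qquad\text{on the front}.\tag{3.18}$$

Call an integral curve of $\mathcal D_i$ an *$i$-ray*. Followed backward, it stays in $D_\sigma$ until it reaches $s=-1$ or, if $i\ge2$, the front. Define the strips

$$P_1=\{|s-x/\bar\lambda_1|\le\eta(2+s)\},\qquad P_i=\{|s-x/\bar\lambda_i|\le2\eta(2+s)\}\quad(i\ge2).$$

By (3.5), they have three properties for small $\epsilon$.

- An $i$-ray that is outside $P_i$ stays outside when followed backward.
- A point of the front outside $P_i$ is outside $P_1$.
- An $i$-ray spends a time $O(\eta)$ in $P_j$ if $\lambda_j\ne\lambda_i$.

At $s=-1$, (2.15) gives $w_i=o(1)$ for $i\ge2$. It also gives $w_1=o(1)$ outside $P_1$, since there $\mu\gtrsim_\eta h^{2/3}$ by (2.14).

Let $N(s)$ be the largest value of $|w_i|$ outside $P_i$, over all $i$ and all times up to $s$. Each mixed product in (3.17) has a factor whose speed differs from $\lambda_i$. So its integral along an $i$-ray up to time $s$ is at most $CK^2\eta+CK\int_{-1}^sN$. Outside $P_i$ we also have $w_i^2\le CKN$. Integrating (3.17) first for $i=1$, and then for $i\ge2$ with the help of (3.18), we obtain

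$$N(s)\le CK^2\eta+CK\int_{-1}^sN+o(1).$$

By Gronwall's inequality, $N\le C_K\eta$ for small $\epsilon$. Therefore the mixed products contribute at most $C_K\eta$ along *every* ray.

We now bound the four components. For $s\le0$ we have $\mu\ge\delta^2h$, so (2.15) gives

$$|w_1|\le(1+C\beta)\delta^{-2}+C_K\eta.\tag{3.19}$$

Behind the front, $P_1$ lies in $s\le4\eta$, because $\bar\lambda_1<0$. Integrating (3.17) from $s=0$ inside $P_1$, and using the bound for $N$ outside, we see that (3.19) holds throughout $D_\sigma$.

For $i=2,3$, it follows from (3.17) and (3.18) that $|w_i|\le|R_i|\sup|w_1|+C_K\eta$.

Consider finally a $4$-ray that starts at time $s_0$. Along it,

$$|w_4(s)|\le|w_4(s_0)|+C_K\eta+\int_{s_0}^sw_4^2.\tag{3.20}$$

If the ray starts at $s=-1$, or on the front outside $P_1$, then $|w_4(s_0)|\le C_K\eta$ and $w_4$ stays $O_K(\eta)$. Otherwise $|s_0|\le4\eta$. In that case, for small $\beta$ and then small $\eta$,

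$$|w_4(s_0)|+C_K\eta\le\delta(1+C\beta)+C'_K\eta\le\delta':=\frac{1+\delta}2.$$

Here the first inequality uses (3.18), (3.19) and (2.3). Comparing (3.20) with the Riccati equation gives

$$|w_4|\le\frac{\delta'}{1-\delta'(1+4\eta)}\le\frac2{1-\delta'}.$$

Thus $|\hat U_\xi|=|W|\le K_0$, where $K_0$ is independent of $K$ once $\eta$ and $\epsilon$ are small. Taking $K\ge2K_0$ improves (3.7).

### End of the proof

By (3.13) and Lemma 3.2, the solution continues to $D_1$, and (3.5)–(3.7) hold there. The difference of two solutions satisfies the hypotheses of Lemma 3.1 with $F=G=0$. Hence the solutions obtained for different $h$ agree where their domains overlap.

Return to the original variables. Taking $h$ slightly larger than $\theta$, we have covered the points near the origin with $0\le s\le\theta$, $\theta>0$ and $0\le\xi\le\frac32M\theta$.

It remains to treat the points with $0\le s\le\theta$ and $x\ge M\theta$. Let $x\approx h$. On $s=0$, $0\le\theta\lesssim h$, (2.14) gives $\mu\gtrsim h^{2/3}$. By (2.13), the data there, rescaled by $h$, differ from $\bar U$ by $O(h^{1/3})$ in every $C^n$. Extend them to the plane and solve the ordinary Cauchy problem for (2.1) for a unit rescaled time.

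Since $M$ is large and $\beta$ is small, the solution at the points in question depends only on the given data. For the same reason, it agrees with the previous solutions on overlaps. The pieces match to infinite order across $s=0$, so their union is smooth except at the origin.

We now have a solution over $Q^*$ near the origin. By (2.13), (2.14), (3.5), (3.8) and (3.13), it is tempered, it tends to the planar shock at the origin, and

$$|\nabla U|+|\nabla^2\varphi|\lesssim1/d.\tag{3.21}$$

Its boundary value differs from $H(\nabla\varphi)$ by a flat function. So Lemma 2.2 applies with $\Gamma=Q^*$. It gives a solution on $[-t_0,0]\times\mathbb R^2$, with the same front near the origin.

Translate time by $t_0$. Assertions 2 and 3 of Theorem 1.1 follow from Lemma 2.2, and assertion 4 follows from (3.21) and Theorem 1.2. A large dilation of $(t,x,y,\varphi)$ makes the derivatives of $U^\pm$ and $\varphi_y$ up to order $k$ as small as we wish at $t=0$. This gives assertion 1 and proves the theorem. ∎

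## Appendix A. Proofs of the lemmas

**Proof of Lemma 2.1.** For a normal shock of speed $p$, let $z=\bar u^--p>\bar c^-$. The jump relations read

$$u=\bar u^--\frac2{\gamma+1}\Big(z-\frac{(\bar c^-)^2}z\Big),\qquad P=\bar P^-+\frac{2\bar\rho^-}{\gamma+1}\big(z^2-(\bar c^-)^2\big).$$

Hence $du/dp>0>dP/dp$. At $\beta=0$ we have $l_{1,4}=\frac{\gamma+1}4\big(du\mp dP/(\rho c)\big)$, so $H^1>|H^4|$. Also $|\bar\lambda_1|/\bar\lambda_4=(\bar c-\bar u)/(\bar c+\bar u)<1$. ∎

**Proof of Lemma 2.2.** We use the variables $(t,x,y)$, and write $\mathcal N$ for the quasilinear form of (1.1) solved for $\partial_t$.

*Extension.* Extend $\varphi$, and then $U-\bar U$, to $t\le0$. To do so, take a dyadic partition of unity in $d$, apply Stein's extension operator [St, Chapter VI] to each rescaled piece, and cut off. The domains are uniformly Lipschitz, so the extensions are tempered and retain the assumed bounds on the functions and their first derivatives.

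Next cut off $\varphi$ and $U-\bar U$ outside a small ball, so that $U-\bar U$ and $\nabla\varphi$ are uniformly small. The restriction of $\mathcal N(U)$ to $\{(s,\theta)\in\Gamma,\ x\ge\varphi\}$ is flat. Let $F$ be a smooth, compactly supported extension of it.

*Behind the shock.* We solve

$$\mathcal N(U+V)=\mathcal N(U)-F,\qquad V|_{t=0}=0,$$

backward in time. The equation determines each $\partial_t^nV|_{t=0}$, and these are flat because $U$ is tempered. By Borel's lemma, they are the time derivatives of a flat, compactly supported $V_0$. Then $F_1=\mathcal N(U+V_0)-\mathcal N(U)+F$ is smooth and vanishes to infinite order on $t=0$.

Solve $\mathcal N(U+V_0+V_1)-\mathcal N(U+V_0)=-F_1$ backward, with $V_1=0$ at $t=-1/j$. While $\|V_1\|_{H^3}$ is small, the energy estimates for symmetric hyperbolic systems give

$$\frac d{d|t|}\|V_1\|_{H^n}\le\frac{C_n}{|t|}\|V_1\|_{H^n}+\frac{C_n}{|t|^{N_n}}\|V_1\|_{H^{n-1}}+C_n\|F_1\|_{H^n}.$$

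Here the norms are defined with the symmetrizer, and the middle term is absent for $n=0$. The first coefficient comes from $|\nabla U|\lesssim1/|t|$, and higher derivatives of $U$ enter only the middle term.

Induction on $n$ gives $\|V_1\|_{H^n}\le C_{n,N}|t|^N$ for all $n$ and $N$, uniformly in $j$, on an interval independent of $j$. Letting $j\to\infty$, we obtain a flat $V=V_0+V_1$. It has compact support by finite speed of propagation, and $\mathcal N(U+V)=0$ over $\Gamma$ behind the front.

*Ahead of the shock.* On the front over $\Gamma$, the function $\tilde H(\nabla\varphi,U+V)-\bar U^-$ is flat. Extend it to a flat, compactly supported function on the whole front, which we may take small.

The front is noncharacteristic for states near $\bar U^-$. So the equation determines all derivatives in $\xi=x-\varphi$ of a solution with this trace, and they are flat functions of $(t,y)$. Apply Borel's lemma in $\xi$, and use that $\varphi$ is tempered. We obtain a flat, small, compactly supported $W$ with the given trace, such that $\mathcal R=\mathcal N(\bar U^-+W)$ vanishes to infinite order on the front. Then $\mathcal R\mathbf 1_{x\ge\varphi}$ is smooth.

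Solve $\mathcal N(U^-)=\mathcal R\mathbf 1_{x\ge\varphi}$ backward for a short time, with $U^-=\bar U^-+W$ at $t=0$. The incoming flow is supersonic, so all its characteristics cross the front into $x>\varphi$. The energy identity on $x\ge\varphi$, run backward, shows that $U^-=\bar U^-+W$ there. Hence (2.2) holds over $\Gamma$, and $U^-$ solves (1.1) in $x\le\varphi$.

Finally, replace $U^-$ by the solution of (1.1) with the same data at $t=-t_0$. For small $t_0$ it exists for $|t|\le t_0$, and by the forward energy identity it is unchanged in $x\le\varphi$, $t\le0$. In particular, its Taylor series at the origin is that of $\bar U^-$. The last assertion follows by taking the ball, and then $t_0$, small. ∎

**Proof of Lemma 2.3.** For part 1, cut off $f$ to have compact support. Let $\mathcal Pf(\varrho,a,\theta)$ be the Taylor polynomial of $f(\varrho,\cdot,\cdot)$ at $(0,0)$, consisting of the terms of weight less than $m$. Set

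$$w=-\int_r^\infty f\,d\varrho+\int_0^\infty\mathcal Pf\,d\varrho=-\int_r^{\omega^3}f\,d\varrho+\int_0^{\omega^3}\mathcal Pf\,d\varrho-\int_{\omega^3}^\infty(f-\mathcal Pf)\,d\varrho.$$

Outside a conic neighborhood of the negative $r$ axis, the first integral on the right is $O(\omega^m)$. The integrands of the other two are bounded by finite sums of $\omega^j\varrho^{(m-j)/3-1}$, with $j<m$ and $j>m$ respectively. So they are $O(\omega^m)$ too.

A derivative in $(a,\theta)$ of weight $j$ obeys the same formula with $m-j$ in place of $m$. Derivatives in $r$ are given by the equation. A homogeneous cutoff near the negative $r$ axis finishes the proof.

Part 2 is the same, integrating in $a$ from $-\infty$, because $\Omega\cap\{r=0\}$ does not meet the positive $a$ axis.

For part 3, take

$$w=w_0(a_i,\theta)+\frac1{c_i}\int_{a_i}^af\Big(\frac{g(b,\theta)-g(a_i,\theta)}{c_i},\,b,\,\theta\Big)\,db.$$

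The path of integration avoids the origin, since $(\theta,g-c_ir)$ is constant and nonzero on it. By homogeneity and compactness, $\omega$ along the path is comparable to its value at the endpoint. Differentiating under the integral gives the bounds of $\mathcal O^m$ on a conic neighborhood of $\Omega\setminus\{0\}$, and we cut off outside it. ∎

**Proof of Lemma 3.1.** Multiply $V$ and $\psi$ by a cutoff in $s$ that vanishes near $s=-1$ and equals one for $s\ge0$. The errors are bounded by $C_\tau I$. The domain has the form $D=\{-1\le s\le\chi(\xi,\theta)\}$, where $\chi$ is bounded and has Lipschitz constant at most $\beta/k_0+1/M$ in $(\xi,y)$. Extend the coefficients by projecting onto the convex set $D$. Extend $V$ and $\psi$ to smooth, compactly supported functions that vanish for $s\le-1$.

Let $(V',\psi')$ be the solution in (M1) whose sources are those of $(V,\psi)$, restricted to $D$. Apply (3.2) to $e^{\tau\chi}(V-V',\psi-\psi')$. The terms containing $\nabla\chi$ are absorbed, because $\beta/k_0+1/M$ is small. The remaining sources are supported in $s\ge\chi$, so the right side stays bounded as $\tau\to\infty$. Therefore $(V,\psi)=(V',\psi')$ in $D$, and (3.2) holds with all norms restricted to $D$.

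For large $\tau$ and small $\epsilon$, the terms with $K'$ and $\epsilon^{1/8}$ are absorbed. The bound on slices follows from the energy identity for the symmetrized system. The slanted faces contribute with the favorable sign, and (3.2) controls the trace on $\xi=0$. The intersection in the last assertion has the same form as $D$, and it needs no cutoff. ∎

**Proof of Lemma 3.2.** Let $J$ be the range of $\theta$ on the top face of $D_\sigma$. Extend $U|_{s=\sigma}$ from that face to the plane, close to $\bar U$ and equal to it outside a bounded set, and solve (2.1) for $s$ near $\sigma$. Extend $\varphi$ smoothly, with small gradient and compact support.

By (2.2) and the equation, these extensions determine the trace and all normal derivatives of an upstream flow on the front. At $s=\sigma$ and $\theta\in J$, they agree with those of $U^-$. By Borel's lemma in $\xi$, there are upstream data at $s=\sigma$ that have these normal derivatives for every $\theta$, and that equal $U^-$ near the front when $\theta\in J$.

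The resulting data are compatible to all orders, so (M2) gives a solution for $s$ slightly larger than $\sigma$. By finite speed of propagation, its upstream trace is that of $U^-$ on $D'_{\sigma'}$, for $\sigma'$ close to $\sigma$. It matches the given solution to infinite order on the top face, since the data determine all derivatives there. ∎

## References

[AS] L. Abbrescia and J. Speck, *The emergence of the singular boundary from the crease in 3D compressible Euler flow*, arXiv:2207.07107.

[Al] S. Alinhac, *Blowup of small data solutions for a quasilinear wave equation in two space dimensions*, Ann. of Math. **149** (1999), 97–127.

[BS] S. Benzoni-Gavage and D. Serre, *Multidimensional hyperbolic partial differential equations*, Oxford University Press, 2007.

[BW] J. Bourgain and W. Wang, *Construction of blowup solutions for the nonlinear Schrödinger equation with critical nonlinearity*, Ann. Scuola Norm. Sup. Pisa **25** (1997), 197–215.

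[BSV] T. Buckmaster, S. Shkoller and V. Vicol, *Shock formation and vorticity creation for 3d Euler*, Comm. Pure Appl. Math. **76** (2023).

[Ch] D. Christodoulou, *The formation of shocks in 3-dimensional fluids*, European Mathematical Society, 2007.

[CW] J.-F. Coulombel and M. Williams, *The Mach stem equation and amplification in strongly nonlinear geometric optics*, Amer. J. Math. **139** (2017).

[Hu] V. M. Hur, *Wave breaking in the Whitham equation*, Adv. Math. **317** (2017), 410–437.

[Jo] F. John, *Formation of singularities in one-dimensional nonlinear wave propagation*, Comm. Pure Appl. Math. **27** (1974), 377–405.

[KWYY] S. Klainerman, Q. Wang, S. Yang and P. Yu, *Inevitable shock formation for 3-D compressible Euler flows*, arXiv:2608.09843.

[LS] J. Luk and J. Speck, *Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity*, Invent. Math. **214** (2018), 1–169.

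[Ma1] A. Majda, *The stability of multidimensional shock fronts*, Mem. Amer. Math. Soc. **41** (1983), no. 275.

[Ma2] A. Majda, *The existence of multidimensional shock fronts*, Mem. Amer. Math. Soc. **43** (1983), no. 281.

[MR] A. Majda and R. Rosales, *A theory for spontaneous Mach stem formation in reacting shock fronts. I*, SIAM J. Appl. Math. **43** (1983), 1310–1334.

[Mer] F. Merle, *Construction of solutions with exactly k blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. **129** (1990), 223–240.

[Me1] G. Métivier, *The block structure condition for symmetric hyperbolic systems*, Bull. London Math. Soc. **32** (2000), 689–702.

[Me2] G. Métivier, *Stability of multidimensional shocks*, in Advances in the theory of shock waves, Birkhäuser, 2001, 25–103.

[MPSW] W. Mostert, D. I. Pullin, R. Samtaney and V. Wheatley, *Singularity formation on perturbed planar shock waves*, J. Fluid Mech. **846** (2018).

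[NS] P. I. Naumkin and I. A. Shishmarëv, *Nonlinear nonlocal equations in the theory of waves*, American Mathematical Society, 1994.

[Om] A. Omelchenko, *Curvature deposition and vorticity generation in three-dimensional shock–weak-discontinuity interactions*, arXiv:2609.20289.

[St] E. M. Stein, *Singular integrals and differentiability properties of functions*, Princeton University Press, 1970.

[SK] B. Sturtevant and V. A. Kulkarny, *The focusing of weak shock waves*, J. Fluid Mech. **73** (1976), 651–671.

[TR] E. G. Tabak and R. R. Rosales, *Focusing of weak shock waves and the von Neumann paradox of oblique shock reflection*, Phys. Fluids **6** (1994), 1874–1892.

[Wh57] G. B. Whitham, *A new approach to problems of shock dynamics. Part I. Two-dimensional problems*, J. Fluid Mech. **2** (1957), 145–171.

[Wh74] G. B. Whitham, *Linear and nonlinear waves*, Wiley, 1974.
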